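\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ST}{\ol{\mathrm{ST}}}
\DeclareMathOperator{\Spec}{Spec}
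\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}

\title[Singularities in modular compactifications]{A classification of the complete intersection singularities of irreducible curves in modular compactifications of $\M_{g,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the complete intersection singularities that an irreducible curve can have in a compactification of $\M_g$ by reduced Gorenstein curves with a proper good moduli space, as $g$ ranges over the large genera. They are exactly the double points $A_r$. For every $r<g$ we construct such a compactification of $\M_{g,n}$ containing all irreducible curves with singularities $A_1,\dots,A_r$. Conversely, we show that an irreducible curve with an ordinary triple point never occurs. If the moduli space is projective then $r\le 6$, and if the stack is Deligne--Mumford then $r\le 2$. We deduce that in large genus the Hassett--Keel program cannot be carried out with reduced Gorenstein curves at $\alpha=5/9$.
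\end{abstract}

\maketitle

\section{Introduction}

To compactify $\M_{g,n}$ by a moduli space of curves, one must first decide which singularities to allow. In genus one every Gorenstein singularity is available \cite{Smy11}. Bozlee, Kuo, and Neff \cite{BKN} classified the resulting Deligne--Mumford stacks, and Battistella, Di Lorenzo, and Pernice \cite{BDP} extended the classification to Artin stacks with proper good moduli spaces. Battistella \cite{Bat} constructed Gorenstein compactifications in genus two, and \cite{BKN} proposes to construct and classify compactifications in all genera. In this paper we find the complete intersection singularities that are available for irreducible curves when the genus is large.

We work over $\C$, and we write $\Sigma$ for the divisor of markings and $A_k$ for the singularity $y^2=x^{k+1}$.

\begin{definition}
Let $\cG_{g,n}$ be the closure of $\M_{g,n}$ in the stack of reduced, connected, projective Gorenstein curves with $n$ distinct smooth markings and $\omega(\Sigma)$ ample. A \emph{good compactification} is a non-empty open substack $\X\subseteq\cG_{g,n}$ that has a proper good moduli space.
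\end{definition}

The stack $\cG_{g,n}$ is of finite type \cite[Section 2]{TV} and has affine diagonal.

\begin{definition}
A \emph{degeneration} of a pointed curve $Y$ is a $\Gm$-equivariant family over $\A^1$ with fiber $Y$ over $1$. The \emph{weight} of a line bundle on a degeneration is the order of vanishing at $0$ of a non-zero invariant rational section. If no line bundle is named, we mean the Hodge line bundle $\lambda=\det H^0(\omega)$.

Let $\cA^r_{g,n}\subseteq\cG_{g,n}$ be the stack of curves whose singularities are among $A_1,\dots,A_r$ and in which every singular point that disconnects the curve is a node. A curve in $\cA^r_{g,n}$ is \emph{semistable} if it has no degeneration of positive weight in $\cA^r_{g,n}$. We write $\ol\M_{g,n}[r]$ for the locus of semistable curves.
\end{definition}

Our first theorem says that every double point is available.

\begin{theorem}[= Theorem \ref{thm:construction}]\label{thm:A}
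Let $2\le r<g$ and $n\ge0$. Then $\ol\M_{g,n}[r]$ is a smooth good compactification. Every irreducible curve with singularities among $A_1,\dots,A_r$ is a closed point of it with finite automorphism group.
\end{theorem}

In arbitrary genus, good compactifications containing $A_r$ were constructed for $r=2$ by Schubert \cite{Sch}, for $r=3$ by Hassett and Hyeon \cite{HH}, and for $r=4$ by Alper, Fedorchuk, Smyth, and van der Wyck \cite{AFSW}. Gori, Modin, and Pernice \cite{GMP2,GMP3} recently defined a stack of admissible $A_r$-stable curves. They proved that it has a proper good moduli space for $r\le5$, and they conjecture this for all $r$. Our stack is different from theirs, and we do not prove their conjecture. The condition on disconnecting points is what makes all $r$ tractable. For tacnodes, it is one of the choices studied by Codogni, Tasin, and Viviani \cite{CTV}.

Our second theorem is a converse. It applies to good compactifications $\X$ satisfying one of the following conditions, in which $g_0$ is an absolute constant.
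\begin{enumerate}
\item[(a)] $n=0$, $g\ge226$, and $\X$ contains $\M_g$.
\item[(b)] $n$ is arbitrary, $g\ge g_0$, and the curves in $\X$ are local complete intersections.
\end{enumerate}

\begin{theorem}\label{thm:B}
Let $\X$ be a good compactification satisfying \textup{(a)} or \textup{(b)}. Then every complete intersection singularity of an irreducible curve in $\X$ is of type $A_k$ for some $k$. If $\X$ is Deligne--Mumford, then $k\le2$.
\end{theorem}

Both assertions are sharp, by Theorem \ref{thm:A} and by \cite{Sch}. The theorem also restricts reducible curves.

\begin{corollary}\label{cor:planar}
Under \textup{(a)} or \textup{(b)}, every planar singularity of a curve in $\X$ is of type $A$ or $D$. In particular, no curve in $\X$ has the singularity $y^3=x^4$.
\end{corollary}

By contrast, every smoothable singularity occurs in one of Smyth's compactifications \cite{Smy13}, whose curves need not be Gorenstein. Projectivity imposes a further bound.

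\begin{theorem}[see Theorem \ref{thm:projective}]\label{thm:C}
Let $\X$ satisfy \textup{(a)} or \textup{(b)}. If its good moduli space is projective, then $k\le6$ in Theorem \ref{thm:B}. If a positive multiple of $13\lambda-(2-\alpha)(\delta-\psi)$ descends to an ample line bundle, then $\alpha>5/9$.
\end{theorem}

Tasin and Viviani \cite[Question 1.1]{TV}, following Alper and Halpern-Leistner, ask whether the $\alpha$-semistable locus of $\cG_{g,n}$ is an algebraic stack whose good moduli space is the log canonical model $\ol M_{g,n}(\alpha)$, polarized by this class. They prove that the locus contains $\M_g$ when $n=0$ and $\alpha\ge(3g+8)/(8g+4)$ \cite[Theorem 1.5]{TV}. If it is locally closed, it is then open in $\cG_{g,0}$, and Theorem \ref{thm:C} applies.

\begin{corollary}
The answer to \cite[Question 1.1]{TV} is negative for $n=0$, $g\ge226$, and $\frac{3g+8}{8g+4}\le\alpha\le\frac59$.
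\end{corollary}

Both main proofs study the set of all models of one curve over a valued field. In Section \ref{sec:domains} we describe the models in $\cA^r_{g,n}$ by radii, as is done in genus one in \cite{RSW,BKN}, using the clusters of roots familiar from \cite{DDMM}. Finding a semistable limit becomes a linear program, and Section \ref{sec:construction} deduces the valuative criteria of \cite{AHLH} from this. Our notion of semistability is an instance of that of \cite{HL,Hei}, and our use of Rees algebras follows \cite{ABHX}. In Section \ref{sec:classification} we test an arbitrary $\X$ on families with automorphisms. Symmetric curves were used in a related way in \cite{Smy13}. Section \ref{sec:projective} treats projectivity.

Some questions remain. We do not show that the bound $k\le 6$ is attained, although \cite{AFS} predicts that it is. We do not decide which singularities $D_k$ occur on reducible curves. Finally, our argument excludes a singularity that is not a complete intersection only when the curve deforms to one excluded above.

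\section{Examples}

Here are the degenerations that govern the paper. The weights of $\lambda$ and $\delta$ are among the characters computed in \cite{AFS}. Put
\[
w(2h)=h^2,\qquad w(2h+1)=h(h+1)/2 .
\]

\begin{example}\label{ex:hyp}
Suppose $Y$ contains a hyperelliptic curve $y^2=f(x)$, with $f$ monic of degree $k+1$, attached by nodes at its one or two points at infinity. Give $(x,y)$ the weights $(2,k+1)$ if $k$ is even, and $(1,\frac{k+1}2)$ if $k$ is odd. Rescaling degenerates this subcurve to $y^2=x^{k+1}$. Adding the weights of the differentials $x^i\,dx/y$ for $0\le i<\lfloor k/2\rfloor$ shows that the degeneration has weight $w(k)$. So $Y$ is not semistable if this degeneration lies in $\cA^r_{g,n}$ and $k\ge 2$.
\end{example}

\begin{example}\label{ex:A7}
Suppose $Y$ is irreducible and its only singularity is an $A_7$. A weighted blowup of $Y\times\A^1$ degenerates $Y$ to its normalization joined by two nodes to $y^2=x^8$. The action is inverse to that of Example \ref{ex:hyp}, so $\lambda$ has weight $-6$. A local equation for $\delta$ is the product of the discriminant of an octic and the parameters of the two nodes. Hence $\delta$ has weight $-56+2=-54$.
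\end{example}

\begin{example}\label{ex:D4}
Suppose $Y=E\cup D$, where $E$ is an unmarked smooth curve of genus one meeting $D$ in three nodes. Embed $E$ as a plane cubic $F_3+F_2+F_1+F_0=0$ with these three points at infinity, where $F_i(x,y)$ is homogeneous of degree $i$. The equation
\begin{equation}\label{eq:cubic}
F_3+uF_2+u^2F_1+u^3F_0=0
\end{equation}
degenerates $E$ to three lines through an ordinary triple point $D_4$. Here $\lambda$ has weight $1$ and $\delta$ has weight $12-3=9$. The central fiber does not depend on $E$.
\end{example}

\section{Preliminaries}

\subsection{Good moduli spaces}

For a discrete valuation ring $R$ with uniformizer $t$, let
\[
\Theta_R=[\Spec R[u]/\Gm],\qquad \ST_R=\big[\Spec\big(R[s,u]/(su-t)\big)/\Gm\big],
\]
where $s$ and $u$ have opposite weights $\pm1$. Each has a unique closed point $0$.

\begin{theorem}\label{thm:gms}
Let $\X$ be an algebraic stack of finite type over $\C$ with affine diagonal.
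\begin{enumerate}[(i)]
\item \cite[Theorem A]{AHLH} $\X$ has a separated good moduli space if and only if all maps from $\Theta_R\setminus0$ and $\ST_R\setminus0$ to $\X$ extend over $0$.
\item \cite{Alp}, \cite[Theorem A.8]{AHLH} A good moduli space $\pi:\X\to X$ takes disjoint closed sets to disjoint closed sets. If $X$ is proper, every point of $\X$ over the fraction field of a discrete valuation ring has a limit after a finite extension.
\item \cite[Theorem 4.12]{AHR} If $\pi:\X\to X$ is a good moduli space and $Y$ is a closed point, then $\Aut(Y)$ is reductive. Over an \'etale neighborhood of $\pi(Y)$, the map $\pi$ is $[\Spec A/\Aut(Y)]\to\Spec A^{\Aut(Y)}$, with $Y$ corresponding to a fixed point.
\end{enumerate}
\end{theorem}

\subsection{Models and formal fibers}

Let $\kappa\supseteq\C$ be algebraically closed. Let $\K$ be the completed algebraic closure of $\kappa((t))$, with $\log|t|=-1$ and valuation ring $\OO$. Our curves over $\K$ are reduced, projective, and defined over finite extensions of $\kappa((t))$. A \emph{model} of such a curve $C$ is a flat projective model over $\OO$ with reduced special fiber. It is an \emph{$\X$-model} if it defines an $\OO$-point of $\X$.

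The \emph{genus} of a singular point is its delta invariant, minus its number of branches, plus one. The genus of a type 2 point of the Berkovich curve $C^\an$ is the genus of its residue curve. We use the following standard dictionary; see \cite{Bos,BL,Duc}, and \cite[Section 6.7]{BLR} for contractions.
\begin{enumerate}[(F1)]
\item The components of the special fiber of a model $M$ give a finite set $S(M)$ of type 2 points. This is a bijection from models to finite sets of type 2 points meeting every irreducible component of $C$. Inclusion of sets corresponds to domination of models.
\item The connected components of $C^\an\setminus S(M)$ are the \emph{formal fibers} $U_z$, indexed by the closed points $z$ of the special fiber. The ends of $U_z$ correspond to the branches at $z$. The genus of $z$ is the first Betti number of $U_z$ plus the sum of the genera of its points.
\item The complete local ring of the special fiber at $z$ is the reduction of the ring of functions $f$ on $U_z$ with $|f|\le1$. Suppose the reduction $\bar f$ vanishes at $z$. If $\bar f$ has finite order $d$ on a branch, then $f$ maps that end onto the end of the open unit disc with degree $d$. If $\bar f$ is zero on a branch, then $|f|$ is bounded away from $1$ near that end. If all the orders are finite, then $f$ is a finite map to the disc, of degree equal to their sum.
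\end{enumerate}
By the versal deformation of $A_k$ and by (F3), the point $z$ is an $A_k$ if and only if
\begin{equation}\label{eq:domain}
U_z\cong\{y^2=f(x),\ |x|<1\}
\end{equation}
for a monic polynomial $f$ of degree $k+1$ with all its roots in the open unit disc.

\subsection{Norms}

We identify an $\OO$-lattice in a $\K$-vector space with the ultrametric norm of which it is the unit ball. Suppose norms $\|\cdot\|_i$ have a common orthogonal basis $(e_j)$, as any two do, and let $\theta_i\ge0$ be rational numbers with sum $1$. Their \emph{mean} is the norm with the same orthogonal basis and $\|e_j\|=\prod_i\|e_j\|_i^{\theta_i}$. It is the largest ultrametric norm bounded by the function $\prod_i\|\cdot\|_i^{\theta_i}$. Thus it is independent of the basis and monotone in each $\|\cdot\|_i$. Note also that two comparable norms with the same determinant are equal.

A Gorenstein model $M$ of a pointed curve gives a lattice in $H^0(C,\omega(\Sigma)^m)$, which we call its lattice \emph{in degree $m$}. Since the special fiber is reduced, a section is integral if it is integral at the generic points of that fiber. So the corresponding norm is
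\begin{equation}\label{eq:norm}
\|\eta\|_M=\max_{v\in S(M)}|\eta|_v ,
\end{equation}
where $|\cdot|_v$ depends only on $v$. On the skeleton of an annulus with coordinate $u$ we have $|h\cdot(du/u)^m|_v=|h|_v$. Hence $\log|\eta|_v$ is convex along the skeleton of an unmarked annulus, and it is continuous up to the endpoints.

\begin{definition}
A family of models $M_s$, indexed by an interval of $\Q$, is a \emph{geodesic} if, in every degree $m\ge2$, the norm of $M_{(1-\theta)s+\theta s'}$ is the mean of those of $M_s$ and $M_{s'}$ with weights $1-\theta$ and $\theta$.
\end{definition}

Fix a generator $e$ of $\det H^0(C,\omega)$ and put
\[
\Phi(M)=-\log\|e\|,
\]
using the norm given by the lattice $H^0(M,\omega)$. A larger lattice has a larger value of $\Phi$.

\subsection{Gorenstein singularities}\label{sec:gor}

Let $z$ be a Gorenstein point of a reduced curve, and let $\eta$ generate $\omega$ at $z$, with a pole of order $c_i$ on the $i$th branch. A function $f$ on the normalization belongs to $\cO_z$ if and only if $\sum_i\Res_i(hf\eta)=0$ for all $h\in\cO_z$. If $z$ has genus zero, it is smooth or a node. Otherwise
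\begin{equation}\label{eq:conductor}
c_i\ge2\quad\text{and}\quad\sum_i(c_i-2)=2g(z)-2 .
\end{equation}
If $z$ has genus one and two branches, it is a tacnode. See \cite[Appendix A]{Smy11} and \cite[Section 4]{TV} for these facts. On a reduced, connected, projective Gorenstein curve, a singular point other than a node is not a base point of $\omega$ \cite[Theorem D]{Cat}.

\section{Contractions of hyperelliptic domains}\label{sec:domains}

In this section and the next, $2\le r<g$ and $\cA=\cA^r_{g,n}$, and all models are $\cA$-models unless we say otherwise. A disconnecting $A_k$ with $k\ge3$ specializes to another such point \cite[Proposition 2.7 and Remark 2.8]{GMP3}. So $\cA$ is a smooth open substack of $\cG_{g,n}$.

Fix a large $m_0$. We write $\cA=[H/\GL]$, where the smooth quasi-projective variety $H$ parametrizes curves with a basis of $H^0(\omega(\Sigma)^{m_0})$. If $x\in H(\K)$ represents $C$, the models of $C$ are given by the $\gamma\in\GL(\K)$ with $\gamma x\in H(\OO)$. A model is determined by its lattice in degree $m_0$.

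Let $C\in\cA(\K)$, possibly singular. Its \emph{skeleton} $\Gamma\subseteq C^\an$ is the smallest connected subgraph containing all cycles, markings, singular points, and points of positive genus. The vertices of $\Gamma$ are the markings and the \emph{interior vertices}, which are the points of positive genus or of valence at least three. Thus a node of $C$ lies in the middle of an edge of infinite length. An interior vertex $v$ has positive \emph{degree} $2g(v)-2+\mathrm{val}(v)$, and these degrees sum to $2g-2+n$.

\begin{definition}
A \emph{domain of type $k$}, for $2\le k\le r$, is a connected component $U$ of the complement of finitely many type 2 points, such that $U$ has the form \eqref{eq:domain}, $U$ contains no marking, and $C^\an\setminus U$ is connected. The \emph{core} $Z(U)$ is the set of vertices in $U$.
\end{definition}

The ends of $U$ lie on $\Gamma$. Indeed, if there are two they lie on a cycle, and if there is one, both sides of it have positive genus. The core and its complement both span connected subgraphs, and at most two edges leave the core. By (F2) the degrees of the vertices of the core sum to $k-1$. Since $2(r-1)<2g-2+n$,
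\begin{equation}\label{eq:small}
\text{two cores never contain all the interior vertices.}
\end{equation}
In particular no edge leaving a core ends at a marking.

Choose a presentation \eqref{eq:domain} of $U$. The preimage of an open subdisc containing at most two roots contains no vertex. The preimage of an open subdisc containing at least three roots is a domain. Its complement is connected because every component of the rest of $U$ reaches an end of $U$.

Let $D_U$ be the smallest closed disc containing the roots, and let $\xi$ be its maximal point. If all the roots coincide, $D_U$ is a point and the core is one singular point of $C$. Otherwise, the \emph{children} of $U$ are the preimages of the residue discs of $D_U$ that contain at least three roots.

The one or two points over $\xi$ are vertices. This is clear if there is one point and it has positive genus. In the other cases the residual double cover has at most two branch points. Each end of $U$ gives one direction of $\Gamma$ over $\xi$. Each residue disc with a positive even number of roots gives two, and each residue disc with an odd number $\ge3$ of roots gives one. As there are at least three roots, lying in at least two residue discs, each point over $\xi$ has valence at least three. Thus $Z(U)$ consists of the points over $\xi$ and the cores of the children.

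\begin{lemma}\label{lem:nested}
If $U'\subseteq U$ are domains, then $U'=x^{-1}(D)$ for an open disc $D$.
\end{lemma}

\begin{proof}
Translate and rescale $x$ so that it has a zero and supremum $1$ on $U'$, and let $D$ be the unit disc in this coordinate. We apply (F3) to $x$ on $U'$. If $\bar x$ is non-zero on every branch, then $U'\to D$ is finite of degree at least two, so $U'=x^{-1}(D)$.

Otherwise $U'$ has type $2h+1$ and $\bar x$ is zero on one branch. It then has order at least $h+1\ge2$ on the other. So one end of $U'$ is the whole preimage of the end of $D$, while the other end has its boundary point in $x^{-1}(D)$. Then $x^{-1}(D)\setminus U'$ and $C^\an\setminus x^{-1}(D)$ are disjoint non-empty compact sets with union $C^\an\setminus U'$. This contradicts the definition of a domain.
\end{proof}

\begin{lemma}\label{lem:laminar}
Two cores are disjoint or nested. If $Z(U')\subsetneq Z(U)$, then $U'$ lies in a child of $U$. The domains with a given core are totally ordered by inclusion, and they have the same children.
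\end{lemma}

\begin{proof}
Suppose $Z(U)=Z_1\sqcup Z_2$ and $Z(U')=Z_2\sqcup Z_3$, with $Z_1,Z_2,Z_3$ disjoint and non-empty. The set $Z_4$ of remaining vertices is non-empty by \eqref{eq:small}. Each $Z_i\cup Z_{i+1}$, with indices modulo $4$, spans a connected subgraph, so some edge joins $Z_i$ to $Z_{i+1}$. At most two edges leave $Z(U')$, so exactly one edge joins $Z_1$ to $Z_2$. Within $U$, this edge separates the two ends of $U$.

This is impossible. If there is one point over $\xi$, both ends start from it. If there are two, every residue disc of $D_U$ contains an even number of roots. At least two of the discs contain roots, and these give two edge-disjoint paths between the points over $\xi$.

Now let $Z(U')\subseteq Z(U)$. Shrinking the disc in \eqref{eq:domain} gives a domain $U''\subseteq U\cap U'$ with the same core as $U'$, and $U''=x^{-1}(D)$ by Lemma \ref{lem:nested}. If $D$ omits a root, then $U''$ lies in a child of $U$. So does $U'$, because it is connected and does not contain the vertices bounding that child. If $D$ contains all the roots, then the cores are equal. In that case each of $U,U'$ is obtained from $U''$ by extending its ends by a common length, so they are nested. Finally, the children are the maximal domains whose core is strictly contained in $Z(U)$, so they depend only on the core.
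\end{proof}

Call a collection of domains \emph{admissible} if its members are pairwise disjoint and cover the singular points of $C$ other than nodes.

\begin{lemma}\label{lem:models}
Taking the formal fibers of positive genus is a bijection from models of $C$ to admissible collections. The set $S(M)$ consists of the boundary points of the domains and the interior vertices outside them. In particular, $C$ has a model.
\end{lemma}

\begin{proof}
Given an admissible collection, let $S$ be the set described. Since $\omega(\Sigma)$ is ample on $C$, the set $S$ meets every irreducible component. For the same reason, each component of $C^\an\setminus S$ other than the given domains is a disc with at most one marking, an annulus, or two discs meeting in a node. So (F1) gives a model with the allowed singularities.

The degree of $\omega(\Sigma)$ on the component $v\in S$ is $2g(v)-2$, plus at least $1$ for each direction of $\Gamma$ at $v$, where a direction into a domain counts at least $2$. This is positive, so the model lies in $\cA$.

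Conversely, the formal fibers of positive genus of a model $M$ form an admissible collection, and its other formal fibers contain no interior vertex. Hence $S(M)\supseteq S$. Any further points of $S(M)$ would give a nodal tree of rational curves on which $\omega(\Sigma)$ has total degree at most zero. For the last assertion, take small domains around the singular points.
\end{proof}

The domains with core $Z$ are indexed by their \emph{radius} $\rho$, the length to which they extend along the edges leaving $Z$. If $Z$ is a singular point of $C$, this length is infinite, and we measure a signed radius from an arbitrarily chosen domain. Let $\cU(Z,\rho)$ be the collection consisting of the domain of radius $\rho$. If $Z$ is not a singular point, we also allow $\rho=0$, and let $\cU(Z,0)$ be the collection of children. The allowed radii form an interval $I_Z\subseteq\Q$.

\begin{lemma}\label{lem:linear}
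Let $Z_1,\dots,Z_l$ be disjoint cores of types $k_1,\dots,k_l$. Let $\mathcal W$ be a collection of domains whose cores are disjoint from the $Z_i$. Let $P$ be the set of $\rho\in\prod I_{Z_i}$ for which $\mathcal W\cup\bigcup_i\cU(Z_i,\rho_i)$ is admissible, and let $M_\rho$ be the corresponding model. Then:
\begin{enumerate}[(i)]
\item $P$ is defined in $\Q^l$ by finitely many strict or weak linear inequalities;
\item $\Phi(M_\rho)=\sum_iw(k_i)\rho_i+\mathrm{const}$;
\item the norms of $M_\rho$ are continuous in $\rho$, and line segments in $P$ are geodesics.
\end{enumerate}
\end{lemma}

\begin{proof}
The condition on $\rho$ is that domains do not overlap on any edge joining two cores. This gives (i). It also shows that $P$ is preserved by decreasing a coordinate within $I_{Z_i}$.

We claim that $\Phi$, and the logarithm of the determinant norm in each degree $m\ge2$, are affine on $P$. It is enough to decrease one radius from $\rho$ to $\rho'$ and show that each quantity changes by $\rho-\rho'$ times a constant depending only on the type and on $m$.

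Let $M,M'$ be the two models, and let $U=U_z$ be the domain of radius $\rho$. Let $M''$ be the model, not necessarily in $\cA$, with $S(M'')=S(M)\cup S(M')$. The map $M''\to M'$ contracts rational curves to nodes, so it does not change the cohomology of $\omega$ or of $\omega(\Sigma)^m$. The map $M''\to M$ is an isomorphism away from $z$. The resulting change in the determinant of cohomology is an alternating sum of lengths of sheaves supported at $z$. It therefore depends only on the formal completion over $z$, that is, on $U$ and $S(M')\cap U$.

So we may compute the change on the projective curve $y^2=f(x)$, marked at infinity. Center $x$ at a root of $f$. The two models are then two $\OO$-points of the affine space of monic polynomials. They differ by the action of $t^{\rho-\rho'}\in\Gm(\K)$, with the weights of Example \ref{ex:hyp}. An equivariant line bundle on this affine space is given by a character, and the claim follows. For $\lambda$ the character was computed in Example \ref{ex:hyp}, which gives (ii).

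The set $S(M_\rho)$ consists of fixed points and of points moving at unit speed with $\rho_i$ along the edges leaving $Z_i$. This remains true when $\cU(Z_i,\rho_i)$ is the collection of children, where the moving points are those over $\xi$. By \eqref{eq:norm}, each $\log\|\eta\|_{M_\rho}$ is continuous and convex on $P$. So at a point of a segment the norm is at most the mean of the norms at the endpoints. By the claim the two have the same determinant, so they are equal.
\end{proof}

From now on $P$ denotes the set in Lemma \ref{lem:linear} for which $\mathcal W$ is empty and $Z_1,\dots,Z_l$ are all the maximal cores. They are disjoint by Lemma \ref{lem:laminar}. We call a model \emph{maximal} if it maximizes $\Phi$ among all models of $C$.

\begin{proposition}\label{prop:LP}\hfill
\begin{enumerate}[(i)]
\item Every maximal model belongs to $P$. Any two are joined by a geodesic of maximal models.
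\item Every other model is the start of a geodesic along which $\Phi$ strictly increases.
\item If $\Phi$ is bounded above, a maximal model exists. This is the case if $C$ is smooth.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the finitely many domains obtained from the maximal cores by taking children one or more times. Call such a domain $U$ \emph{missing} from a model $M$ if it is not contained in a domain of $M$. If nothing is missing, then $M\in P$ by Lemma \ref{lem:laminar}.

Otherwise let $U$ be a minimal missing domain. A domain containing a boundary point of $U$ contains the core of the parent of $U$, by Lemma \ref{lem:laminar}, and so it contains $U$. Hence every domain of $M$ that meets $U$ lies in $U$. Either one of these has core $Z(U)$, or by minimality they are exactly the children of $U$. In both cases they form a collection $\cU(Z(U),\rho)$, and we may increase $\rho$ to the radius of $U$. By Lemma \ref{lem:linear} this is a geodesic along which $\Phi$ strictly increases. It reduces the number of missing domains.

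Repeating this, we replace any model outside $P$ by a model in $P$ with larger $\Phi$. Since $P$ is convex and $\Phi$ is affine on it, (i) and (ii) follow.

For (iii), the closure of $P$ in $\mathbb R^l$ is a polyhedron, on which an affine function bounded above attains its supremum. So there is a bounded sequence in $P$ on which $\Phi$ tends to its supremum. The norms of these models in degree $m_0$ are bounded above and have bounded determinants. The models are therefore given by matrices $\gamma$ for which the entries of $\gamma^{\pm1}$ are bounded by a fixed constant.

The set of all $\gamma$ with this bound and with $\gamma x\in H(\OO)$ is the set of $\K$-points of a finite union of affinoids. We may choose the affinoids so that on each of them $\Phi$ is the logarithm of the absolute value of an invertible function. By the maximum principle, the supremum is attained.

If $C$ is smooth, the edges leaving cores have finite length, so $P$ is bounded.
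\end{proof}

\section{Construction of the moduli spaces $\ol\M_{g,n}[r]$}\label{sec:construction}

\begin{theorem}\label{thm:construction}
The locus $\ol\M_{g,n}[r]$ is open in $\cA$ and has a proper good moduli space. Every irreducible curve in $\cA$ is a closed point of $\ol\M_{g,n}[r]$ with finite automorphism group.
\end{theorem}

We first relate geodesics to degenerations. A degeneration of the curve represented by $x\in H$ is given by a cocharacter $\nu$ of $\GL$ for which $\lim_{u\to0}\nu(u)x$ exists in $H$. For a torus $T\subseteq\GL$, Sumihiro's theorem covers $H$ by finitely many $T$-invariant affine opens on which $\lambda$ has a homogeneous generator. We call these \emph{$T$-charts}, and we choose finitely many homogeneous generators for the ring of each.

\begin{lemma}\label{lem:ST}
Let $M,M'$ be models over $R=\kappa[[t]]$ of the same curve, joined by a geodesic. Then the map $\ST_R\setminus0\to\cA$ that they define extends over $0$, and the curve over $0$ is the special fiber of the midpoint. The induced degeneration of the special fiber of $M$ has weight $\Phi(M')-\Phi(M)$.
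\end{lemma}

\begin{proof}
Let $M$ lie over $s\ne0$ and $M'$ over $u\ne0$. For $m$ divisible by $m_0$, let $B_m$ be the pushforward to $\ST_R$ of the bundle $H^0(\omega(\Sigma)^m)$. Choose a basis $(e_j)$ of the lattice of $M$ such that $(t^{a_j}e_j)$ is a basis for $M'$. Then $B_m$ is free on the $s^{a_j}e_j$. Its pullback along $s=u=t^{1/2}$ is the lattice of the midpoint.

The fiber of the algebra $B=\bigoplus B_m$ at $0$ is therefore the homogeneous coordinate ring of the special fiber of the midpoint. By Nakayama's lemma $B$ is generated by $B_{m_0}$, and $\Proj B$ is a flat family with this fiber over $0$.

The markings are given by residue maps $B_m\to\cO$. These extend over $0$, and they are surjective there because they are surjective on the midpoint. Since $\cA$ is open and every point specializes to $0$, the whole family lies in $\cA$.

Finally, if $e$ generates $\lambda$ on $M$ and $t^ae$ generates it on $M'$, then $s^ae$ generates it on $\ST_R$. So on the line $u=0$, the invariant section $e$ has order $-a=\Phi(M')-\Phi(M)$.
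\end{proof}

\begin{lemma}\label{lem:maximal}
A model is maximal if and only if its special fiber is semistable.
\end{lemma}

\begin{proof}
If a model is not maximal, then Proposition \ref{prop:LP}(ii) and Lemma \ref{lem:ST}, applied after a finite extension, give a degeneration of its special fiber of positive weight.

Conversely, let $x\in H(\OO)$, and suppose $\nu$ gives a degeneration of the reduction $\bar x$ of weight $w>0$. Choose a chart for $\nu$ containing the limit. The generators of negative weight vanish at $\bar x$, so they have absolute value less than $1$ at $x$. Hence $\nu(t^\epsilon)x\in H(\OO)$ for small rational $\epsilon>0$. This changes $\Phi$ by $\epsilon w$.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $C\in\cA(\K)$ have a degeneration of weight $w$ with central fiber $C'$, and let $M'$ be a model of $C'$. For all large $N\in\Q$ there is a model $M_N$ of $C$ with the same special fiber as $M'$ and with
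\[
\Phi(M_N)=\Phi(M')+Nw .
\]
The generators used to define $\Phi$ here do not depend on $M'$.

Moreover, fix a homogeneous basis of the bundle $H^0(\omega(\Sigma)^m)$ on $\A^1$. For large $N$, the lattice of $M_N$ written in the basis over $t^N$ equals the lattice of $M'$ written in the basis over $0$.
\end{lemma}

\begin{proof}
Write the degeneration as $\nu(u)x\to x'$, and let $M'$ be given by $\gamma x'\in H(\OO)$. The points $\gamma\nu(t^N)x$ converge to $\gamma x'$, and $H(\OO)$ is open in $H(\K)$. So for large $N$ they define models $M_N$ with the same reduction. The lattices of a vector bundle on $H$ are locally constant in any local trivialization over $\K$, which gives the last assertion. Applying it to $\lambda$ gives the formula for $\Phi$.
\end{proof}

\begin{proposition}[Deformation-openness]
The locus $\ol\M_{g,n}[r]$ is open in $\cA$.
\end{proposition}

\begin{proof}
Let $T\subseteq\GL$ be a maximal torus. Consider whether a point $x$ of a $T$-chart has a degeneration of positive weight, given by a cocharacter of $T$, with limit in that chart. This depends only on which generators vanish at $x$. Taking $\GL$-orbits, we see that the unstable locus is constructible.

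It remains to show that semistability is stable under generization. If a model has semistable special fiber, then $\Phi$ is bounded above by Lemma \ref{lem:maximal}. By Lemmas \ref{lem:models} and \ref{lem:compare}, the generic fiber has no degeneration of positive weight.
\end{proof}

\begin{proposition}\label{prop:criteria}
Every map from $\ST_R\setminus0$ or $\Theta_R\setminus0$ to $\ol\M_{g,n}[r]$ extends over $0$.
\end{proposition}

\begin{proof}
In both cases the extension will be $\Proj B$, with $B$ the pushforward algebra. The formation of $B$ commutes with completing $R$ and passing to the algebraic closure of its residue field. So we may take $R=\kappa[[t]]$. For $\ST_R$, the result now follows from Proposition \ref{prop:LP}(i) and Lemmas \ref{lem:ST} and \ref{lem:maximal}.

A map from $\Theta_R\setminus0$ consists of a maximal model $M$ of a curve $C$ and a degeneration of $C$ to a semistable curve $C'$. The degeneration filters each $H^0(C,\omega(\Sigma)^m)$. Choose a basis $(e_j)$ of the lattice of $M$ adapted to the filtration. Then $B_m$ is free over $R[u]$ on elements $u^{a_j}e_j$.

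Let $\Lambda_N$ be the lattice spanned by the $t^{Na_j}e_j$. The pullback of $B_m$ along $u=t$ is $\Lambda_1$. As in Lemma \ref{lem:ST}, it is enough to find a maximal model whose lattice is $\Lambda_1$ in every degree.

The degeneration has weight $w=0$. Indeed, the induced action of $\Gm$ on $C'$ and its inverse give product degenerations of $C'$ of weights $\pm w$. By Lemma \ref{lem:compare}, $\Phi$ is bounded on the models of $C'$ by $\Phi(M)$. So $C'$ has a maximal model $M'$.

The group of roots of unity in $\Gm$ acts on the skeleton of $C'$. It is divisible, so it fixes the vertices and half-edges. It is torsion and acts by isometries, so it fixes the edges pointwise. Thus it preserves $M'$, and the lattices of $M'$ are graded.

The models $M_N$ of Lemma \ref{lem:compare} have semistable special fiber, so they are maximal. Write $M_N=M_{\rho(N)}$ and $M=M_\rho$, with $\rho(N),\rho\in P$. Since the lattice of $M'$ is graded, the $M_N$ satisfy the condition for a geodesic in degree $m_0$ for large $N$. A model is determined by its lattice in that degree. So Lemma \ref{lem:linear}(iii) gives $\rho(N)=\rho'+Nd$ for large $N$, with $\rho',d\in\Q^l$.

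By Lemma \ref{lem:linear}(i), it follows that $\rho+d\in P$. This model is maximal, because $\Phi$ is constant in the direction $d$. Moreover,
\[
\rho+d=\lim_{N\to\infty}\Big(\big(1-\tfrac1N\big)\rho+\tfrac1N\rho(N)\Big).
\]
Fix a degree. For large $N$, the norm of $M_N$ is within a constant factor $c$ of that of $\Lambda_N$. Take means with $\Lambda_0$, the lattice of $M$. Then the norm of the $N$th model on the right is within a factor $c^{1/N}$ of that of $\Lambda_1$. By continuity, the lattice of $M_{\rho+d}$ is $\Lambda_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:construction}]
By Theorem \ref{thm:gms}(i) and Proposition \ref{prop:criteria}, there is a separated good moduli space.

Let $Y\in\cA$ be irreducible, and let $M$ be the constant model of $Y_\K$, with $S(M)=\{v\}$. If a domain contained $v$, its connected complement would lie in one formal fiber of $M$, contradicting \eqref{eq:small}. So every domain lies in a domain of $M$. Thus $M$ is the point of $P$ at which all radii are largest, and it is the unique maximal model.

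It follows that $Y$ is semistable and that each of its non-trivial degenerations has negative weight. A degeneration with semistable central fiber has weight zero, so $Y$ has no non-trivial degeneration in $\ol\M_{g,n}[r]$. By Theorem \ref{thm:gms}(iii) and the Hilbert--Mumford criterion, $Y$ is a closed point with finite automorphism group.

In particular $\M_{g,n}$ is a dense open substack. Properness of the good moduli space may therefore be tested on families with smooth generic fiber. These have limits by Proposition \ref{prop:LP}(iii) and Lemma \ref{lem:maximal}.
\end{proof}

\section{Classification of the singularities of irreducible curves}\label{sec:classification}

We now prove Theorem \ref{thm:B}. Let $\pi:\X\to X$ be the good moduli space of a good compactification, and take $\kappa=\C$. We will build a family whose stable limit has two overlapping genus one subcurves as in Example \ref{ex:D4}, exchanged by an automorphism. We then show that $\X$ cannot contract either of them.

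\begin{lemma}\label{lem:average}
Let $(C,p)\in\X(\K)$.
\begin{enumerate}[(i)]
\item The identity component of the automorphism group of any curve in $\X$ is a torus.
\item Some $\X$-model of $(C,p)$ has a special fiber that is closed in $\X$.
\item Suppose $\omega$ is ample on every $\X$-model of $(C,p)$, and let $M_1,\dots,M_l$ be $\X$-models. Then there is an $\X$-model whose norm on each $H^0(C,\omega^m)$, $m\ge2$, is the equally weighted mean of theirs. Its special fiber is a specialization of that of $M_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The identity component of $\Aut(Y)$ acts faithfully on the normalization of $Y$ and fixes a point on each component of genus at most one. So it is solvable. At a closed point it is also reductive, hence a torus. By Theorem \ref{thm:gms}(iii), every other automorphism group embeds in that of a closed point. This proves (i).

An $\X$-model exists by Theorem \ref{thm:gms}(ii), and all $\X$-models give the same map $\Spec\OO\to X$. Let $Y$ be the closed point of $\X$ over the image of the closed point, and put $T=\Aut(Y)^\circ$. Lift the map to the chart of Theorem \ref{thm:gms}(iii), and let $o\in\Spec A$ be the fixed point.

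If one $\X$-model is given by $x\in(\Spec A)(\OO)$, the others are given by the $\gamma\in T(\K)$ for which $\gamma x$ is integral. Their reductions all have $o$ in their $T$-orbit closures. Choose a cocharacter $\nu$ with $\nu(u)\bar x\to o$. For small $\epsilon>0$, the point $\nu(t^\epsilon)x$ is integral and reduces to $o$. This proves (ii).

For (iii), let $M_i$ be given by $\gamma_ix$, with $\gamma_1=1$. Choose $\gamma\in T(\K)$ with $\gamma^l=\prod\gamma_i$. For a homogeneous $f\in A$,
\[
|f(\gamma x)|^l=\prod_i|f(\gamma_ix)|\le1 .
\]
So $\gamma x$ is integral, and $f$ vanishes on its reduction whenever $f(\bar x)=0$. Write $\gamma=\gamma_0\mu(t^\epsilon)$, with $\gamma_0\in T(\OO)$, $\mu$ a cocharacter, and $\epsilon>0$. Then the reduction of $\gamma x$ is $\bar\gamma_0\lim_{u\to0}\mu(u)\bar x$, a specialization of $\bar x$.

By (ii), $\omega$ is ample on $Y$, so $H^0(\omega^m)$ is a vector bundle near $o$. It has a homogeneous basis on an invariant neighborhood of $o$, and this neighborhood contains all the reductions. The basis is orthogonal for all our models. The norm of each basis vector at $\gamma x$ is the geometric mean of its norms at the $\gamma_ix$.
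\end{proof}

The next lemma fixes the constant $g_0$.

\begin{lemma}\label{lem:gonality}
There is a constant $g_0$ such that the following hold under \textup{(b)}.
\begin{enumerate}[(i)]
\item If $M$ is an $\X$-model of a smooth curve $C$, then $S(M)$ contains every point of $C^\an$ whose residue curve has gonality greater than $g/8$.
\item $\X$ contains every smooth pointed curve of gonality greater than $g/8$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z$ be a complete intersection point of multiplicity $\mu$ and embedding dimension $e+1$, so that $\mu\ge2^e$. Let $\mathfrak m$ be its maximal ideal. The ideal generated by $\mathfrak m^{11}$ has colength $11\mu$ in the normalization, and $\mathfrak m^{11}$ has colength at most $(e+2)^{10}$ in $\cO_z$. There are at most $\mu$ branches, so
\[
g\ge g(z)\ge10\mu-(\log_2\mu+2)^{10}.
\]
For large $g$ this forces $\mu\le g/8$. By (F3), a lift of a general element of $\mathfrak m$ maps $U_z$ to a disc with degree $\mu$. So every residue curve in $U_z$ has gonality at most $\mu$, which proves (i).

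For (ii), deform the given curve so that the generic fiber lies in $\X$, and take an $\X$-model. By (i), its formal fibers all have genus zero. So it is nodal, and it is the stable model.
\end{proof}

We now construct the test curves. Let $V=\langle\sigma,\tau\rangle\cong(\mathbb Z/2)^2$ act on $W=\PP^1$ by $\tau(x)=-x$ and $\sigma(x)=1/x$. No point of $W$ is fixed by all of $V$.

\begin{definition}
A \emph{bridge} is a nodal curve $B=F\cup W\cup\sigma F$ with an action of $V$ and a $\tau$-fixed point $q_F\in F$, of one of the following kinds.
\begin{enumerate}
\item[(I)] $F=\PP^1$, with $\tau(y)=1/y$ and $q_F=1$. The points $0,\infty\in F$ are glued to $2,-2\in W$.
\item[(II)] $F$ is an elliptic curve, with $\tau=-1$ and $q_F$ a point of order two. The origin of $F$ is glued to $0\in W$.
\end{enumerate}
\end{definition}

In both cases $B$ has genus two, and $B/\langle\tau\rangle$ and $B/V$ are chains of rational curves.

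Let a finite group $G\supseteq V$ act on a smooth curve $C_0$, and let $q\in C_0$ have stabilizer $\langle\tau\rangle$. Glue $G\times_VB$ to $C_0$ by identifying $hq_F$ with $hq$ for all $h\in G$. We obtain a nodal curve $Y_0$ of genus $g(C_0)+3|G|/4$. We choose the data so that this genus is $g$.

Under (a), let $G$ be the alternating group of order $60$. Let $C_0\to\PP^1$ be a $G$-cover with $a$, $b$, and $c$ branch points of orders $2$, $3$, and $5$. Such a cover exists whenever $a,b,c\ge2$. Indeed, the local monodromies of each order can be chosen in a Sylow subgroup with product $1$, and elements of orders $2$, $3$, and $5$ generate $G$. By the Riemann--Hurwitz formula, $Y_0$ has genus
\[
104+15(a-2)+20(b-2)+24(c-2),
\]
which takes every value $g\ge226$.

Under (b), let $G=V$ and write $g=4\gamma+b$ with $2\le b\le5$. Let $C_0$ be a connected $V$-cover of a general curve of genus $\gamma$, with $b$ branch points, one of which has monodromy $\tau$. Then $C_0$ has genus $g-3$. Its gonality is at least that of its quotient, so it is at least $(\gamma+2)/2>g/8$.

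The stabilizer of each node of $Y_0$ is trivial or acts by $-1$ on both branches. So $Y_0$ has a $G$-equivariant smoothing, with an independent parameter for each orbit of nodes \cite{ACV}. Choose one over $\C[[t]]$ in which the nodes on $C_0$ have thickness $2$ and the others have thickness $1$. We call its generic fiber $C$ a \emph{test curve} of kind (I) or (II).

Write $v_0,v_F,v_W\in C^\an$ for the points corresponding to $C_0,F,W$. A tuple $p$ of markings of $C$ is \emph{central} if it specializes to distinct points of $C_0$ that are smooth on $Y_0$. For such $p$ we have $(C,p)\in\X(\K)$. Under (a) this is assumed. Under (b) it follows from Lemma \ref{lem:gonality}(ii), because the gonality of $C$ is at least that of $C_0$.

\begin{lemma}\label{lem:invariant}
Suppose that $(C,p)$ has an $\X$-model that is not nodal, for some central $p$. Then, for some central $p'$, the curve $(C,p')$ has an $\X$-model $M$ that is not nodal and for which $S(M)$ is $G$-invariant and contains $v_0$.
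\end{lemma}

\begin{proof}
Let $M_1$ be the given model. Under (a), apply Lemma \ref{lem:average}(iii) to its translates by $G$. The resulting model $M$ has $G$-invariant lattices, so it is $G$-invariant. Its special fiber $Y$ is not nodal, being a specialization of that of $M_1$.

Suppose $v_0$ lies in a formal fiber $U_z$. Then $z$ is a $G$-fixed point of positive genus. By Section \ref{sec:gor}, the fiber of $\omega$ at $z$ is a one-dimensional quotient of the representation $H^0(Y,\omega)$. As $G$ is perfect, this quotient is trivial, so $H^0(C,\omega)^G\ne0$. But $C/G$ has genus zero, because $Y_0/G$ is a chain of rational curves. Hence $v_0\in S(M)$.

Under (b), every $\X$-model with central markings contains $v_0$, by Lemma \ref{lem:gonality}(i). A component of $C^\an\setminus\{v_0\}$ that is a disc contains at most one marking, and all formal fibers in it have genus zero. By ampleness of $\omega(\Sigma)$, it contains no component of the model. So the markings lie on the component $v_0$, and $\omega$ is ample.

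For each $h\in G$, the special fiber of $hM_1$ lies in $\X$ for one choice of markings on $v_0$, hence for a general choice. We can therefore choose a central $p'$ for which all the $hM_1$ are $\X$-models of $(C,p')$. Now apply Lemma \ref{lem:average}(iii) as before.
\end{proof}

\begin{proposition}\label{prop:nodal}
Let $C$ be a test curve and let $p$ be central. If $C$ is of kind \textup{(II)}, assume that $\X$ is Deligne--Mumford. Then the stable model is the only $\X$-model of $(C,p)$.
\end{proposition}

\begin{proof}
Suppose not. Take $M$ as in Lemma \ref{lem:invariant}, with special fiber $Y$, and let $z\in Y$ have positive genus. View the dual graph of $Y_0$ as a subset of $C^\an$. Since $v_0\in S(M)$, after translating by $G$ we may assume that $U=U_z$ lies in the component of $C^\an\setminus\{v_0\}$ corresponding to $B$.

Call an end of $U$ \emph{dangling} if it does not lie on the dual graph. Beyond such an end lies an unmarked closed disc, in which all formal fibers have genus zero. By ampleness, this disc contributes a single rational component to $Y$, whose only special point is its branch at $z$. The degree of $\omega$ on that component is $c_i-2$, so $c_i\ge3$ for a dangling end.

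\emph{Case 1: $v_W\in U$.} Then $U$ is $V$-invariant and of positive genus, so it has genus two. It has exactly two ends on the dual graph. They lie on the two edges leading to $v_0$, and $\sigma$ exchanges them.

No dangling end is fixed by $V$. Such an end would lie in a disc attached at $v_W$, the only $V$-fixed point of the dual graph in $U$, and would give a $V$-fixed point of $W$. By \eqref{eq:conductor}, there are therefore exactly two branches with $c_i=3$, they form a $V$-orbit, and all other branches have $c_i=2$. Number these two branches $1$ and $2$.

Suppose they are the ends on the dual graph. Then there are no other ends. The quotient $U/\langle\tau\rangle$ is a formal fiber of genus zero with two ends, so it is that of a node. Each end of $U$ maps to it with degree two. Pulling back a coordinate of the node gives $f\in\widehat\cO_z$ that has order two on the first branch and is zero on the second. Then $\sum\Res_i(f\eta)\ne0$, which is a contradiction.

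Suppose instead that they are dangling. Let $t_1,t_2$ be coordinates on the two rational components, vanishing at $z$. Let $b_i\,dt_i/t_i^3$ be the leading term of $\eta$ on branch $i$. For $f$ in the maximal ideal of $z$, let $f_i'$ be its coefficient of $t_i$. Then
\[
0=\sum\Res_i(f^2\eta)=b_1f_1'^{\,2}+b_2f_2'^{\,2}.
\]
So the vectors $(f_1',f_2')$ form a proper subspace of $\C^2$. Choose $(a_1,a_2)\ne0$ with $a_1b_1f_1'+a_2b_2f_2'=0$ for all $f$.

Let $\theta$ be the vector field on the normalization of $Y$ that equals $a_it_i^2\,\partial/\partial t_i$ on these two components and is zero elsewhere. Then $\sum\Res_i(h\,\theta(f)\,\eta)=0$ for all $f,h\in\cO_z$. For $h=1$ this is the choice of the $a_i$, and for $h$ in the maximal ideal there are no poles. So $\theta$ is a vector field on $Y$, vanishing near the markings. It generates translations on a rational component, contradicting Lemma \ref{lem:average}(i).

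\emph{Case 2: $v_W\notin U$.} In a bridge of kind (I) both cycles pass through $v_W$, so the bridge is of kind (II). We may assume $v_F\in U$, and then $z$ has genus one. By \eqref{eq:conductor} there are no dangling ends, so $z$ is a tacnode. By \eqref{eq:domain}, the two ends of $U$ are at the same distance $\rho$ from $v_F$, and $\rho\le1$ because $v_W\notin U$. The same holds for $\sigma U$.

Since $v_0$ is at distance $2$ from $v_F$, the curve $Y$ contains an unmarked chain of smooth rational curves joined by tacnodes and attached by a node at each end. The chain has two components if $\rho<1$ and three if $\rho=1$. A tacnode is determined by an identification of the two tangent lines, so $\Gm$ acts non-trivially on the chain, and hence on $Y$. This contradicts the assumption that $\X$ is Deligne--Mumford.
\end{proof}

Let $\mathcal N\subseteq\X$ be the closed locus of curves that are not nodal, and put
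\[
\X^\circ=\X\setminus\pi^{-1}(\pi(\mathcal N)).
\]
This is an open substack of $\ol\M_{g,n}$, and $\pi$ is injective on its points. By Proposition \ref{prop:nodal} and Lemma \ref{lem:average}(ii), the stable limit of $(C,p)$ is a closed point of $\X$. By Theorem \ref{thm:gms}(ii), it lies in $\X^\circ$.

Now smooth all its nodes except the three where $F\cup W$ meets the rest of the curve in kind (I), or the two on $F$ in kind (II). We obtain the following.

\begin{corollary}\label{cor:elliptic}
Let $j=3$, or let $j=2$ and assume that $\X$ is Deligne--Mumford. Then $\X^\circ$ contains the general stable curve $E\cup D$, where $E$ is unmarked of genus one, $D$ is smooth and connected of genus $g-j$, and the two meet in $j$ nodes.\qed
\end{corollary}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The singularities of a reduced curve can be deformed independently, and those of a curve in $\cG_{g,n}$ are smoothable. So we may deform a complete intersection point arbitrarily and smooth all other points without leaving $\X$.

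A complete intersection singularity that is not a double point deforms to $D_4$. For a planar singularity, add a general cubic to the equation. A non-planar one deforms, by adding general linear and quadratic terms, to a general intersection of two quadric cones in $\A^3$. This can be written $yz=Q(x,y,z)=0$, and it deforms to the planar triple point $yz=Q+\epsilon z=0$. Also, $A_k$ deforms to $A_3$ for $k\ge3$.

It therefore suffices to show that $\X$ contains no irreducible curve whose only singularity is $D_4$ (case $j=3$), nor one whose only singularity is $A_3$ if $\X$ is Deligne--Mumford (case $j=2$).

Suppose it does. Since $\X$ is open, it contains such a curve $Y$ whose pointed normalization $D$ is general in $\M_{g-j,n+j}$. By Corollary \ref{cor:elliptic}, some curve $E\cup D$ lies in $\X^\circ$.

Write $E$ as a plane cubic if $j=3$, and as $y^2=x^4+a_1x^3+\dots+a_4$ if $j=2$, with the nodes at infinity. Choose a smoothing of $Y$ over $\C[[u]]$ whose local equation at the singular point is \eqref{eq:cubic}, respectively $y^2=x^4+ua_1x^3+\dots+u^4a_4$. A weighted blowup of that point shows that the stable limit is $E\cup D$. Since $X$ is separated, $\pi(Y)=\pi(E\cup D)$. This contradicts the definition of $\X^\circ$.
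\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:planar}]
A planar singularity not of type $A$ or $D$ has multiplicity at least three, and its cubic term is zero or a cube. So it deforms to $y^3=x^4$, which has one branch. Smoothing all other singular points gives an irreducible curve in $\X$ that contradicts Theorem \ref{thm:B}.
\end{proof}

\section{Projective compactifications}\label{sec:projective}

Let $\mathcal L\subseteq\cG_{g,n}$ be the open substack of local complete intersection curves with no disconnecting node. It is smooth, and the complement of $\M_{g,n}$ in it is an irreducible divisor, with class $\delta$. By \cite{AC}, its rational Picard group is generated by $\lambda$, $\delta$, and the $\psi_i$.

\begin{theorem}\label{thm:projective}
Let $\X$ be a good compactification satisfying \textup{(a)} or \textup{(b)}, and let $L$ be the pullback of an ample line bundle on its good moduli space. Then $L$ extends from $\X\cap\mathcal L$ to $\mathcal L$. If its class there is $a\lambda-b\delta+\sum c_i\psi_i$, then
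\[
a>9b.
\]
Moreover, no irreducible curve in $\X$ has a singularity $A_k$ with $k\ge7$.
\end{theorem}

\begin{proof}
By Corollary \ref{cor:elliptic} and openness, $\X$ contains the general irreducible nodal curve. Under (b), the smooth curves outside $\X$ have gonality at most $g/8$, so they form a locus of codimension at least two. In either case the complement of $\X$ in $\mathcal L$ has codimension at least two. Hence $L$ and the sections of its powers extend to $\mathcal L$.

Every curve in $\X$ has a section of a power of $L$ that does not vanish at it. So $L$ has non-negative weight on every degeneration in $\mathcal L$ of a curve in $\X$. The degenerations of Examples \ref{ex:A7} and \ref{ex:D4} lie in $\mathcal L$ when $D$ is smooth and connected, and the $\psi_i$ have weight zero on them.

Applying this to a curve $E\cup D\in\X^\circ$ gives $a-9b\ge0$. If equality held, every section of a power of $L$ would be constant along the degeneration. Since the central fiber does not depend on $E$, the map $\pi$ would be constant as $E$ varies with $D$ fixed. But $\pi$ is injective on the points of $\X^\circ$. So $a>9b$.

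If an irreducible curve in $\X$ had an $A_k$ with $k\ge7$, it would deform to a curve as in Example \ref{ex:A7}. This would give $-6a+54b\ge0$, contradicting $a>9b$.
\end{proof}

For $a=13$ and $b=2-\alpha$ the inequality reads $\alpha>5/9$, which completes the proof of Theorem \ref{thm:C}.

\begin{corollary}
Let $7\le r<g$, and suppose that $g\ge g_0$, or that $n=0$ and $g\ge226$. Then the good moduli space of $\ol\M_{g,n}[r]$ is proper but not projective.\qed
\end{corollary}

\end{document}
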